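\documentclass[11pt, oneside]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{theorem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\theoremheaderfont{\normalfont\bfseries}
\theorembodyfont{\itshape}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theorembodyfont{\upshape}
\newtheorem{remark}{Remark}
\newcommand{\qed}{\nopagebreak\par\hspace*{\fill}$\square$\par\vskip2mm}

\newcommand{\GL}{\mathit{GL}}
\newcommand{\SL}{\mathit{SL}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
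\newcommand{\cB}{\mathcal B}
\newcommand{\q}{\mathfrak q}

\title{Cohomological finite generation for power reductive group schemes
over a noetherian base ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\sloppy

\begin{abstract}
Consider a flat affine group scheme $G$ of finite type over a noetherian
ring $k$. We prove that $H^*(G,A)$ is finitely generated for all finitely
generated commutative $G$-algebras $A$ if and only if $A^G$ is finitely
generated for all such $A$, that is, if and only if $G$ is power reductive.
This contains the theorem of van der Kallen for finite flat $G$ and the
theorem of Touz\'e and van der Kallen for $k$ a field. It settles the case
of reductive group schemes, such as $\GL_N$ over $\Z$. No embedding of $G$
in a general linear group is assumed. The same equivalence holds for
algebraic stacks of finite type over $k$ with affine diagonal.
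\end{abstract}

\section{Introduction}

Everything will follow from one vanishing theorem. Fix $N$ and put
$\rho=(N-1,\dots,1,0)$. For $m\geq1$ let $\Delta_m$ and $\nabla_m$ be the
Weyl module and the dual Weyl module of $\GL_N$ over $\Z$ with highest
weight $(m-1)\rho$, and put
$$L_m=\Hom_\Z(\Delta_m,\nabla_m).$$
Throughout, $k$ is a noetherian commutative ring. A \emph{$G$-algebra} is a
finitely generated commutative $k$-algebra $A$ with a rational action of
$G$. An \emph{$AG$-module} is a finitely generated $A$-module with a
compatible action.

\begin{theorem}\label{vanishing}
Let $G=\GL_N$, let $A$ be a $G$-algebra and $M$ an $AG$-module. There is an
integer $e\geq1$ such that $H^i(G,M\otimes_\Z L_m)=0$ for all $i>0$ and all
positive multiples $m$ of $e$. If $pM=0$ for a prime $p$, then $e$ may be
taken to be a power of $p$.
\end{theorem}

\begin{corollary}\label{bounded}
In this situation a single positive integer annihilates all $H^i(G,M)$ with
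$i>0$.
\end{corollary}

\begin{remark}
For finite flat group schemes one integer works for all modules
\cite[Theorem~1]{vdK}. Here it has to depend on $M$, since $\GL_2$ has
modules with nonzero $H^1$ in every positive characteristic.
\end{remark}

\begin{theorem}[Cohomological finite generation]\label{CFG}
For a flat affine group scheme $G$ of finite type over $k$ the following
are equivalent.
\begin{itemize}
\item[(a)] $G$ is power reductive.
\item[(b)] $A^G$ is a finitely generated $k$-algebra for every $G$-algebra
$A$.
\item[(c)] $H^*(G,A)$ is a finitely generated $k$-algebra for every
$G$-algebra $A$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{modules}
If these conditions hold and $M$ is an $AG$-module, then $H^*(G,M)$ is a
noetherian $H^*(G,A)$-module, and $H^{>0}(G,M)$ is annihilated by a positive
integer.
\end{corollary}

Theorem~\ref{CFG} is the case $\X=BG$ of the next result.

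\begin{theorem}\label{stacks}
For an algebraic stack $\X$ of finite type over $k$ with affine diagonal
the following are equivalent.
\begin{itemize}
\item[(a)] $\X$ is adequately affine.
\item[(b)] $H^0(\X,\cA)$ is a finitely generated $k$-algebra for every
quasi-coherent $\cO_\X$-algebra $\cA$ of finite type.
\item[(c)] $H^*(\X,\cA)$ is a finitely generated $k$-algebra for every such
$\cA$.
\end{itemize}
\end{theorem}

To pass from $\GL_N$ to the general case we prove a structure theorem. It
too is a consequence of Theorem~\ref{vanishing}.

\begin{theorem}\label{structure}
Let $\X$ be an adequately affine algebraic stack of finite type over $k$
with affine diagonal, and put $R=\Gamma(\X,\cO_\X)$. There are a faithfully
flat noetherian $R$-algebra $R'$, an integer $N$ and a $\GL_N$-algebra $B$
over $R'$ such that $\X\times_RR'\cong[\Spec B/\GL_N]$.
\end{theorem}

\begin{remark}
The equivalence of (a) and (b) in Theorem~\ref{CFG} is known
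\cite{FvdK,reductive}; the new implication is the one to (c). Over a field
it is the theorem of Touz\'e and van der Kallen \cite{TvdK}, which extends
that of Friedlander and Suslin \cite{FS}. Over a noetherian ring it is due
to Evens \cite{Evens} for finite groups and to van der Kallen \cite{vdK}
for finite flat group schemes. Lau \cite[Proposition~6.5]{Lau} extended the
latter result to stacks presented by a finite flat affine groupoid. These
are special cases of Theorem~\ref{stacks}.
\end{remark}

\begin{remark}
For a reductive group scheme, (c) is proved in \cite{GoodG} when $k$
contains a finite ring. For general $k$ that paper reduces (c) to a bound
on torsion and leaves the bound open; see also the recent account
\cite{GP}. Corollary~\ref{bounded} supplies the bound.
\end{remark}

\begin{remark}
The finite type hypothesis in Theorem~\ref{CFG} is needed. An infinite
product of copies of $\Z/p$ is power reductive over $\F_p$, but its $H^1$
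with coefficients in $\F_p$ has infinite dimension.
\end{remark}

\section{Discussion}

We rely heavily on \cite{GoodG}, and through it on \cite{FS}, \cite{TvdK},
\cite{SvdK} and \cite{FvdK}. Killing cohomology with two Steinberg modules
goes back to Haboush \cite{Haboush} and to \cite{CPSvdK}; it is used over
rings in \cite[Section~3]{FvdK}. Theorem~\ref{vanishing} for algebras with
good Grosshans filtration is in \cite{GoodG}. We remove that hypothesis by
passing to the Grosshans hull and a Frobenius kernel, a device taken from
\cite{TvdK}.

The proof of Theorem~\ref{structure} follows the plan by which Alper, Hall
and Rydh \cite{AHR1,AHR2} treat linearly reductive stabilizers: deform,
algebraize, and apply Tannaka duality. Alper, Hall and Lim \cite{AHL} name
coherent completeness and deformation theory as the obstacles to that plan
for reductive stabilizers, and Alper and Halpern-Leistner \cite{AH} suggest
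that Steinberg modules should help. Theorem~\ref{vanishing} provides the
vanishing needed at both places. Lemma~\ref{GAGA} is a formal GAGA theorem
of the kind studied in \cite{AHL} and \cite[Section~3]{ACHTW}, and
Lemma~\ref{Luna} is a variant of a familiar step in Luna's fundamental
lemma. We prove both in the form we need.

A reader who only wants Theorem~\ref{CFG} for $\GL_N$ needs just the first
and the last proof in Section~\ref{proofs}. These use no stacks.

\section{Conventions}

Unadorned tensor products of modules are over $\Z$. We regard $\GL_N$ and
$\SL_N$ as group schemes over $\Z$; the Hochschild complex of a module does
not depend on the base ring. A \emph{lattice} is a representation that is
free of finite rank over $\Z$. Every representation of $\GL_N$ is the union
of subrepresentations that are finitely generated over $\Z$, and each of
these is a quotient of a lattice \cite{Serre}. The canonical map
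$\Delta_m\to\nabla_m$ is an invariant element $\iota\in L_m$. It is
bijective on highest weight spaces, so it spans a direct summand of the
abelian group $L_m$. As an $\SL_N$-module, $L_m$ is
$\nabla_m\otimes\nabla_m$. We write $A\ltimes M$ for the algebra
$A\oplus M$ in which $M$ is an ideal of square zero.

We use four facts from representation theory.
\begin{itemize}
\item[(R1)] \cite[Section~5]{FvdK} An $\SL_N$-algebra $A$ has an exhaustive
filtration $0\subseteq A_{\leq0}\subseteq A_{\leq1}\subseteq\cdots$ by
submodules, the Grosshans filtration. Its associated graded $\gr A$ is a
subalgebra of a hull $D$, and both are $\SL_N$-algebras. The hull is a
direct sum of modules $\nabla(\lambda)\otimes J(\lambda)$ with trivial
action on $J(\lambda)$. Every element of $D$ has a power in $\gr A$, and
$nD\subseteq\gr A$ for some positive integer $n$.

\item[(R2)] \cite[Proposition~1.4 and Section~2]{GoodG} Suppose an
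$\SL_N$-algebra $D$ has a good Grosshans filtration; a direct sum as in (R1)
has one. Then $D\otimes L_m$ is $\SL_N$-acyclic for all $m$. If $M$ is a
$D\SL_N$-module, then $M\otimes L_m$ is $\SL_N$-acyclic for all
sufficiently large $m$.

\item[(R3)] \cite[Theorem~10.5]{GoodG} Let $G$ be $\GL_N$ or $\SL_N$, let
$A$ be a $G$-algebra and $M$ an $AG$-module. Then $A^G$ is finitely
generated over $k$ and each $H^i(G,M)$ is a finite $A^G$-module. If the
torsion subgroup of $H^*(G,A)$ is annihilated by a positive integer, then
$H^*(G,A)$ is a finitely generated $k$-algebra.

\item[(R4)] \cite[II~3.18, 3.19, 10.2]{Jantzen} Let $q=p^r$ and reduce
modulo $p$. Then $\iota$ identifies $\Delta_q$ with $\nabla_q$, so that
$L_q\cong\End(\nabla_q)$. This module is injective over the Frobenius
kernel $(\SL_N)_r$. Moreover $L_{qm}\cong L_q\otimes L_m^{[r]}$, where
$[r]$ denotes the $r$-th Frobenius twist.
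\end{itemize}

A stack $\X$ is \emph{adequately affine} if, for every surjection
$\cA\to\cB$ of quasi-coherent $\cO_\X$-algebras, each element of
$\Gamma(\X,\cB)$ has a power that lifts to $\Gamma(\X,\cA)$
\cite[Section~4.1]{Alper}. For $\X=BG$ this means that $G$ is power
reductive \cite[Propositions~6 and~10]{FvdK}. Split reductive groups are
power reductive \cite[Theorem~12]{FvdK}. A stack that is affine over an
adequately affine stack is adequately affine. Given two disjoint closed
substacks of an adequately affine stack, there is a global function equal
to $0$ on one and $1$ on the other: lift the idempotent on their union. We
use three deeper facts about stacks.
\begin{itemize}
\item[(S1)] \cite[Theorems~5.3.1 and~6.3.3]{Alper} If $\X$ is adequately
affine and of finite type over $k$, then $R=\Gamma(\X,\cO_\X)$ is finitely
generated over $k$, the map $\X\to\Spec R$ is surjective and closed, and
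$\Gamma(\X,F)$ is a finite $R$-module for coherent $F$.

\item[(S2)] \cite[Theorem~4.3.1]{Alper} An adequately affine noetherian
algebraic space is an affine scheme.

\item[(S3)] \cite[Theorem~8.4]{HR} For noetherian stacks $\Y$ and $\X$,
where $\X$ has affine diagonal, $f\mapsto f^*$ is an equivalence from the
groupoid of morphisms $\Y\to\X$ to the groupoid of right exact symmetric
monoidal functors $\Coh(\X)\to\Coh(\Y)$.
\end{itemize}

Call a coherent sheaf $F$ on $\X$ \emph{faithful} if the automorphism group
of every $x:T\to\X$, with $T$ a scheme, acts faithfully on $x^*F$. The
frame bundle of a faithful vector bundle of rank $N$ is an algebraic space,
affine over $\X$. If $\X$ is noetherian and adequately affine, the frame
bundle is an affine scheme $\Spec B$ by (S2), and then
$\X\cong[\Spec B/\GL_N]$. Quasi-coherent cohomology of $[\Spec B/G]$ is
rational cohomology of $G$, and it has the same cup product.

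\section{Proofs}\label{proofs}

\paragraph{Proof of Corollary~\ref{bounded} and of (c) for $\GL_N$, assuming
Theorem~\ref{vanishing}.}
Take $m=e$. As $L_m\otimes\Q$ is semisimple, there is a $G$-map
$L_m\to\Z$ that sends $\iota$ to a positive integer $n$. So multiplication
by $n$ on $M$ factors through the acyclic module $M\otimes L_m$, and $n$
annihilates $H^{>0}(G,M)$.

Now take $M=A$. The torsion of the noetherian ring $A^G$ is a finitely
generated ideal, so it is also killed by a positive integer. By (R3) the
algebra $H^*(\GL_N,A)$ is finitely generated.
\qed

\paragraph{Proof of Theorems~\ref{CFG} and~\ref{stacks} and of
Corollary~\ref{modules}, assuming Theorems~\ref{vanishing}
and~\ref{structure}.}
We prove Theorem~\ref{stacks}. Assume (a) and take $R'$ and $B$ as in
Theorem~\ref{structure}. The pullback of $\cA$ corresponds to a
$\GL_N$-algebra $A'$ over $R'$. By flat base change,
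$$H^*(\X,\cA)\otimes_RR'\cong H^*(\GL_N,A').$$
We have just seen that the right hand side is a finitely generated
$R'$-algebra. It is therefore generated by finitely many elements of
$H^*(\X,\cA)$. By faithful flatness these generate $H^*(\X,\cA)$ over $R$.
Since $R$ is finitely generated over $k$, we get (c). Clearly (c) implies
(b).

For the implication from (b) to (a) we argue as in
\cite[Proposition~10]{FvdK}. Let $\cA\to\cB$ be surjective and let
$b\in\Gamma(\X,\cB)$, viewed as a map $\cO_\X\to\cB$. Choose a coherent
subsheaf $F$ of the fibre product of modules $\cA\times_\cB\cO_\X$ that
maps onto $\cO_\X$. It gives a graded surjection $\Sym F\to\cO_\X[t]$. Put
$R=\Gamma(\X,\cO_\X)$. Applying (b) to $\Sym F\ltimes\cO_\X[t]$ shows that
$R[t]$ is a finite $\Gamma(\X,\Sym F)$-module. Write the image of
$\Gamma(\X,\Sym^iF)$ as $J_it^i$, with $J_i$ an ideal of $R$. A homogeneous
equation of integral dependence for $t$ gives $J_1+\dots+J_d=R$ for some
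$d$. As $J_iJ_j\subseteq J_{i+j}$, it follows that $J_{d!}=R$. Thus
$t^{d!}$ lifts to $\Gamma(\X,\Sym F)$, and $b^{d!}$ lifts to
$\Gamma(\X,\cA)$.

If $G$ is flat, affine and of finite type, then $BG$ is an algebraic stack
of finite type with affine diagonal. So Theorem~\ref{CFG} follows. The
first assertion of Corollary~\ref{modules} is (c) for $A\ltimes M$. The
second follows from Corollary~\ref{bounded}, because $H^*(G,M)$ embeds in
its base change to $R'$.
\qed

\paragraph{Proof of Theorem~\ref{structure}, assuming
Theorem~\ref{vanishing}.}
We need four lemmas. In them $G$ denotes $\GL_N$.

\begin{lemma}\label{lifting}
Let $M_0\leftarrow M_1\leftarrow\cdots$ be surjections of $G$-modules such
that $E=\bigoplus_n\ker(M_{n+1}\to M_n)$ is an $AG$-module for some
$G$-algebra $A$. Given finitely many elements of $M_0$, there are a lattice
$V$ and compatible $G$-maps $V\to M_n$ such that the image of $V\to M_0$
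contains these elements.
\end{lemma}
\paragraph{Proof of Lemma}
Choose a lattice $V_0$ and a $G$-map $V_0\to M_0$ whose image contains the
given elements. By Theorem~\ref{vanishing} there is an $m$ with
$H^1(G,V_0^*\otimes L_m\otimes E)=0$. Put $V=V_0\otimes L_m^*$. Evaluation
at $\iota$ is a surjection $V\to V_0$. Since $H^1(G,V^*\otimes E)=0$, every
$G$-map $V\to M_n$ lifts to $M_{n+1}$.
\qed

Let $P$ be a $G$-algebra with an invariant ideal $K$. An \emph{adic system}
is a sequence of $(P/K^{n+1})G$-modules $M_n$ with isomorphisms
$M_{n+1}/K^{n+1}M_{n+1}\cong M_n$. Adic systems are the coherent sheaves on
the formal completion of $[\Spec P/G]$ along $K$. They form an abelian
category, and the completion functor $M\mapsto\widehat M=(M/K^{n+1}M)_n$
is exact.

\begin{lemma}\label{GAGA}
If $P^G$ is $K^G$-adically complete, then completion is an equivalence from
$PG$-modules to adic systems.
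\end{lemma}
\paragraph{Proof of Lemma}
We first show that $M^G=\varprojlim(M/K^nM)^G$ for a $PG$-module $M$. There
are exact sequences
$$0\to M^G/(K^nM)^G\to(M/K^nM)^G\to E_n\to0,$$
where $E_n$ is the kernel of $H^1(G,K^nM)\to H^1(G,M)$. Apply (R3) to the
Rees algebra $\bigoplus K^n$. We find that $Q=\bigoplus(K^n)^G$ is finitely
generated, and that $\bigoplus(K^nM)^G$ and $\bigoplus E_n$ are finite
$Q$-modules. So there is a $d\geq 1$ such that, for large $n$,
$$(K^{n+d}M)^G=Q_d\,(K^nM)^G,\qquad E_{n+d}=Q_d\,E_n.$$
As an ideal of $P^G$, the piece $Q_d$ lies between $(K^G)^d$ and $K^G$.
Hence the $(K^nM)^G$ define the $K^G$-adic topology on the finite
$P^G$-module $M^G$, and $M^G=\varprojlim M^G/(K^nM)^G$. Each $E_n$ is
killed by $(K^G)^n$, so by finite generation one power $(K^G)^c$ kills all
of them. For large $n$ the transition map $E_{n+cd}\to E_n$ has image in
$(K^G)^cE_n=0$. Thus $\varprojlim E_n=0$, which proves the claim.

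Applying the claim to $V^*\otimes M$, we see that completion is bijective
on $\Hom(P\otimes V,M)$ for every lattice $V$. Every $PG$-module has a
presentation by two modules of the form $P\otimes V$. So completion is
fully faithful.

Let $(M_n)$ be an adic system. Then $\bigoplus\ker(M_{n+1}\to M_n)$ is a
finite module over the $G$-algebra $\bigoplus K^n/K^{n+1}$. Apply
Lemma~\ref{lifting} to generators of $M_0$. By Nakayama's lemma we get an
epimorphism from the completion of some $P\otimes V$ to $(M_n)$. Do the
same for its kernel. Then $(M_n)$ is the cokernel of a map between
completions of $PG$-modules. By full faithfulness and exactness it is a
completion.
\qed

\begin{lemma}\label{Luna}
Let $g:\Y\to\cZ$ be an affine morphism of finite type of noetherian stacks,
with $\cZ$ adequately affine and $\Gamma(\Y,\cO)$ integral over
$\Gamma(\cZ,\cO)$. Let $\cZ_0\subseteq\cZ$ be a closed substack and put
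$\Y_0=g^{-1}(\cZ_0)$. Suppose that $\Y_0\to\cZ_0$ is an isomorphism and
that every nonempty closed substack of $\Y$ meets $\Y_0$. Then $g$ is
finite.
\end{lemma}
\paragraph{Proof of Lemma}
The quasi-finite locus of $g$ is open and contains $\Y_0$, so it is all of
$\Y$. By Zariski's main theorem \cite[Th\'eor\`eme~16.5]{LMB}, $\Y$ is a
schematically dense open substack of a stack $\overline\Y$ that is finite
over $\cZ$. As $\Y_0\to\cZ$ is a closed immersion, so is
$\Y_0\to\overline\Y$. The stack $\overline\Y$ is adequately affine, so it
has a function $h$ equal to $1$ on $\Y_0$ and to $0$ on
$\overline\Y\setminus\Y$. The zero locus of $h$ in $\Y$ misses $\Y_0$, so
$h$ is a unit of $\Gamma(\Y,\cO)$. That ring is integral over its subring
$\Gamma(\overline\Y,\cO)$, so $h$ is already a unit of the subring. Hence
$\overline\Y=\Y$.
\qed

\begin{lemma}\label{algebraize}
Let $\X$ and $R$ be as in Theorem~\ref{structure}. Let $I\subseteq\cO_\X$
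be a coherent ideal such that $R$ is complete for $J=\Gamma(\X,I)$, and let
$\X_n$ be the closed substack defined by $I^{n+1}$. Suppose there are
vector bundles $W_n$ of rank $N$ on $\X_n$ with
$W_{n+1}|_{\X_n}\cong W_n$ and $W_0$ faithful. Then
$\X\cong[\Spec B/G]$ for a $G$-algebra $B$ over $R$.
\end{lemma}
\paragraph{Proof of Lemma}
\emph{Construction of $B$.}
The frame bundle of $W_0$ is an affine scheme, and that of $W_n$ is a
nilpotent thickening of it. So $\X_n=[\Spec B_n/G]$ for $G$-algebras $B_n$
over $R$. The maps $B_{n+1}\to B_n$ are surjective, with kernel
corresponding to $I^{n+1}/I^{n+2}$. The direct sum of these kernels is an
ideal in the $G$-algebra corresponding to
$\gr_I\cO_\X=\bigoplus I^n/I^{n+1}$.

Apply Lemma~\ref{lifting} to $B_1\leftarrow B_2\leftarrow\cdots$ and to
algebra generators of $B_1$. We get compatible maps of $G$-algebras
$P=R\otimes\Sym V\to B_n$. They are all surjective, because $P\to B_1$ is
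surjective and the kernel of $B_n\to B_1$ is the square of the nilpotent
ideal $\ker(B_n\to B_0)$. Put $K=\ker(P\to B_0)$. Then $(B_n)$ is an adic
system and is a quotient of $\widehat P$.

Let $C$ be the $K^G$-adic completion of $P^G$. Replace $P$ by
$P\otimes_{P^G}C$ and $K$ by the ideal it generates. This does not change
the rings $P/K^{n+1}$. By flatness we now have $P^G=C$, and
Lemma~\ref{GAGA} applies over the base ring $C$. It gives an invariant
ideal $\mathfrak b$ such that $B=P/\mathfrak b$ satisfies
$$B/K^{n+1}B=B_n,\qquad B^G=\varprojlim B_n^G.$$
Put $\Y=[\Spec B/G]$ and $\Y_n=[\Spec B_n/G]\cong\X_n$. A $PG$-module is
killed by $\mathfrak b$ exactly when its completion is. Hence
\begin{equation}\label{complete}
\Coh(\Y)\simeq\varprojlim\Coh(\Y_n).
\end{equation}
In particular every nonempty closed substack of $\Y$ meets $\Y_0$.

\emph{The ring $B^G$ is finite over $R$.}
Apply (S1) to the relative spectrum of $\bigoplus I^n$ over $\X$. It shows
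that $Q=\bigoplus\Gamma(\X,I^n)$ is a finitely generated $R$-algebra and
that $\Gamma(\X,\gr_I\cO_\X)$ is a finite $Q$-module. By the first fact the
ideals $\Gamma(\X,I^n)$ define the $J$-adic topology, so $R$ is complete
for them. The filtration of $B^G$ by the ideals $(K^nB)^G$ is separated.
Its associated graded is a $Q$-submodule of $\Gamma(\X,\gr_I\cO_\X)$, hence
is finite over $Q$. By successive approximation, lifts of finitely many
homogeneous generators generate $B^G$ as an $R$-module. As $B$ is finitely
generated over $C$, and $C$ maps into $B^G$, it follows that $B$ is
finitely generated over $R$.

\emph{Comparison of $\Y$ with $\X$.}
By (\ref{complete}) we have a right exact symmetric monoidal functor
$$\Coh(\X)\to\varprojlim\Coh(\X_n)\simeq\varprojlim\Coh(\Y_n)\simeq\Coh(\Y).$$
By (S3) it comes from a morphism $f:\Y\to\X$ that extends the isomorphisms
$\Y_n\cong\X_n$. Since $B^G=\varprojlim B_n^G$, this is a morphism over
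$R$, and so it is of finite type. The ideal of $B$ generated by $I$ has the
same image in every $B_n$ as $KB$. By (\ref{complete}) the two ideals
coincide, so $f^{-1}(\X_n)=\Y_n$.

Put $\cZ=\Y\times_\X\Y$. Since $\X$ has affine diagonal, $\cZ$ is affine
over $\Y\times_R\Y=[\Spec(B\otimes_RB)/G\times G]$. Therefore $\cZ$ is
adequately affine. The diagonal $\delta:\Y\to\cZ$ is affine, because $\Y$
is also affine over $\Y\times_R\Y$. It is surjective on global functions,
and it is an isomorphism over the preimage $\cZ_0$ of $\X_0$. By
Lemma~\ref{Luna}, $\delta$ is finite. So the relative inertia group of $f$
is finite over $\Y$ and trivial over $\Y_0$. Its augmentation ideal is a
coherent sheaf on $\Y$ whose support misses $\Y_0$, and therefore vanishes.
Thus $f$ is representable.

If $U\to\X$ is smooth with $U$ an affine scheme, then $\Y\times_\X U$ is an
algebraic space and is affine over $\Y$. By (S2) it is an affine scheme. So
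$f$ is affine. As $B^G$ is finite over $R$, Lemma~\ref{Luna} now shows that
$f$ is finite.

The map $\cO_\X\to f_*\cO_\Y$ of coherent sheaves is an isomorphism modulo
every power of $I$. So its kernel and cokernel are supported on a closed
substack $\X'$ disjoint from $\X_0$. Choose $h\in R$ equal to $0$ on $\X_0$
and to $1$ on $\X'$. Then $h\in J$, so $1-h$ is a unit, and it vanishes on
$\X'$. Hence $\X'$ is empty and $f$ is an isomorphism.
\qed

We now prove Theorem~\ref{structure}. First we observe that $\X$ carries a
faithful coherent sheaf. Choose a smooth surjection $u:U\to\X$ with $U$
affine. Then $u$ is affine of finite type, so the algebra $u_*\cO_U$ is
generated by a coherent subsheaf $F$. Suppose an automorphism of
$x:T\to\X$ acts trivially on $x^*F$. Then it acts trivially on
$T\times_\X U$. This says that it becomes the identity on the covering
$T\times_\X U$ of $T$, so it is the identity. Thus $F$ is faithful.

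Fix a prime ideal $\q$ of $R$. By (S1) the fibre of $\X$ over $\q$ is
nonempty. Choose a closed point $x$ of this fibre. Let $\X_0$ be the
closure of $x$ in $\X$ with its reduced structure, let $I$ be its ideal,
and define $\X_n$ by $I^{n+1}$. Then $\Gamma(\X,I)=\q$, and $x$ is the only
point of $\X_0$ over $\q$. As $\X_0$ is reduced, $F|_{\X_0}$ is locally
free at the generic point $x$. The locus where it is not locally free has
closed image in $\Spec R$, and this image does not contain $\q$. So after
inverting an element of $R\setminus\q$ we may assume that $F|_{\X_0}$ is a
faithful vector bundle, say of rank $l$. Then
$\X_0=[\Spec A_0/\GL_l]$, and $\gr_I\cO_\X$ corresponds to a
$\GL_l$-algebra $A$.

Let $V=\Z\oplus\Z^l$ be the sum of the trivial and the standard
representation of $\GL_l$. For any $m$ the representation
$V\otimes\nabla_m$ is faithful, since an element acting trivially on
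$\nabla_m$ and on $\Z^l\otimes\nabla_m$ acts trivially on $\Z^l$. It
therefore defines a faithful vector bundle $W_0$ on $\X_0$. We choose $m$
so that
\begin{equation}\label{unobstructed}
H^2\Bigl(\X_0,\mathcal End(W_0)\otimes_{\cO_{\X_0}}\gr_I\cO_\X\Bigr)
=H^2\bigl(\GL_l,A\otimes\End(V)\otimes\End(\nabla_m)\bigr)=0.
\end{equation}
There are two cases.
\begin{itemize}
\item If $\q$ contains a prime number $p$, then $pA=0$. By
Theorem~\ref{vanishing} and (R4) we may take for $m$ a large power of $p$.
\item If $\q\cap\Z=0$, take $m=1$. By Corollary~\ref{bounded} we get
(\ref{unobstructed}) after inverting a positive integer, which does not
lie in $\q$.
\end{itemize}
The obstruction to extending a lift of $W_0$ from $\X_n$ to $\X_{n+1}$ lies
in $H^2(\X_0,\mathcal End(W_0)\otimes_{\cO_{\X_0}}I^{n+1}/I^{n+2})$, which
is a summand of (\ref{unobstructed}). So $W_0$ extends to a compatible
system of vector bundles $W_n$.

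Let $s\notin\q$ be the product of the elements we have inverted. Return to
the original ring $R$, and let $R_{\q,s}$ be the $\q$-adic completion of
$R[1/s]$. It is noetherian and flat over $R$. Base change from $R[1/s]$ to
$R_{\q,s}$ does not alter the $\X_n$, since $\q^{n+1}$ vanishes on $\X_n$.
By flatness the new stack has $R_{\q,s}$ as its ring of global functions,
and the global sections of $I$ become $\q R_{\q,s}$. So
Lemma~\ref{algebraize} applies, and $\X\times_RR_{\q,s}$ has a faithful
vector bundle.

The image of $\Spec R_{\q,s}$ in $\Spec R$ contains $V(\q)\cap D(s)$. By
noetherian induction finitely many such sets cover $\Spec R$. Let $R'$ be
the product of the corresponding rings $R_{\q,s}$. It is noetherian and
faithfully flat over $R$. Adding trivial summands to make the ranks equal,
we obtain a faithful vector bundle of constant rank on $\X\times_RR'$. Its
frame bundle is the required $\Spec B$.
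\qed

Only Theorem~\ref{vanishing} is left.

\paragraph{Proof of Theorem~\ref{vanishing}.}
Cohomology of $\GL_N$ is the $\mathbb G_m$-invariant part of the cohomology
of $\SL_N$. So it suffices to prove the theorem for $G=\SL_N$.

\emph{The case $pM=0$.}
We may assume that $k$ is an $\F_p$-algebra. Replacing $A$ by $A\ltimes M$,
of which $M$ is a summand, we may also assume $M=A$. Let $\gr A\subseteq D$
be as in (R1).

We claim that each $d\in D$ has a $p$-power in $\gr A$. Apply (R1) to the
polynomial ring $A[t]$ with $t$ invariant. Its Grosshans graded is
$(\gr A)[t]$ and its hull is $D[t]$. So $(t+d)^j\in(\gr A)[t]$ for some
$j=p^aj'$ with $j'$ prime to $p$. The coefficient of $t^{j-p^a}$ is
$j'd^{p^a}$, which proves the claim. As $D$ is finitely generated, there is
one $q=p^r$ with $d^q\in\gr A$ for all $d\in D$.

Let $D'$ be the base change of $D$ along the map $k\to k$, $c\mapsto c^q$.
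It is a $G$-algebra, and it is again a direct sum of modules
$\nabla(\lambda)\otimes J'(\lambda)$ with trivial action on $J'(\lambda)$.
The formula $c\otimes d\mapsto cd^q$ defines a map of $G$-algebras
$$D'^{[r]}\to\gr A,$$
where the twist means that $G$ acts on $D'$ through the $r$-th power of the
Frobenius of $G_{\F_p}$. The image contains all $q$-th powers of elements
of $\gr A$, so $\gr A$ is a finite $D'^{[r]}$-module.

The Frobenius kernel $G_r$ acts trivially on $D'^{[r]}$. Therefore
$(\gr A\otimes L_q)^{G_r}$ is a $D'^{[r]}$-submodule of the finite module
$\gr A\otimes L_q$. It is thus of the form $M'^{[r]}$ for a $D'G$-module
$M'$. By (R4) the module $\gr A\otimes L_q$ is $G_r$-acyclic. The
Hochschild--Serre spectral sequence for $G_r$ \cite[I~6.6]{Jantzen} gives
$$H^i(G,\gr A\otimes L_{qm})
\cong H^i(G,\gr A\otimes L_q\otimes L_m^{[r]})
\cong H^i(G,M'\otimes L_m).$$
By (R2) the last group vanishes for all $i>0$ once $m\geq m_0$. Put
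$e=qp^b$ with $p^b\geq m_0$. Then $\gr A\otimes L_m$ is acyclic for all
multiples $m$ of $e$. The Grosshans filtration is exhaustive and bounded
below, and cohomology commutes with direct limits. So $A\otimes L_m$ is
acyclic too.

\emph{The general case.}
Again we may assume $M=A$. Choose $n\geq1$ with $nD\subseteq\gr A$. Then
$(\gr A)[1/n]=D[1/n]$. By (R2) and the Grosshans filtration,
\begin{equation}\label{invert}
H^i(G,A\otimes L_m)[1/n]=0\qquad\text{for all }i>0\text{ and }m\geq1.
\end{equation}

For a prime $p$ dividing $n$, let $T_p$ be the ideal of $p$-power torsion
in $A$. It is killed by a power of $p$, so it has a finite filtration by
$AG$-modules whose layers are killed by $p$. Apply the first case to these
layers and to $A/(T_p+pA)$, for every $p$ dividing $n$. Let $e$ be a common
multiple of the finitely many integers so obtained. Take a multiple $m$ of
$e$ and an $i>0$, and put $H=H^i(G,A\otimes L_m)$.

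As $T_p\otimes L_m$ is acyclic, $H\cong H^i(G,(A/T_p)\otimes L_m)$. Tensor
the exact sequence
$$0\to A/T_p\xrightarrow{\ p\ }A/T_p\to A/(T_p+pA)\to0$$
with $L_m$. Its last term becomes acyclic, so $pH=H$. This holds for every
prime $p$ dividing $n$, whence $nH=H$. On the other hand $H$ is a finite
$A^G$-module by (R3), so by (\ref{invert}) it is killed by a power of $n$.
Therefore $H=0$.
\qed

\begin{remark}
If $k$ is a G-ring, for instance an excellent ring, then $R'$ in
Theorem~\ref{structure} may be taken \'etale over $R$. Indeed $R$ is then a
G-ring, so the map $R\to R'$ constructed above is regular. By Popescu's
theorem $R'$ is a filtered colimit of smooth $R$-algebras. The faithful
vector bundle descends to a faithful vector bundle over one of them, and a
smooth surjection has a section over an \'etale cover.
\end{remark}

\end{document}
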